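# The entropy of square-triangle tilings is maximal exactly at twelvefold symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random tiling theory explains quasicrystals by entropy: among all tilings by given tiles, those of highest statistical symmetry should be the most numerous. For squares and equilateral triangles, Widom and Kalugin computed the entropy of the twelvefold symmetric phase by the Bethe Ansatz. Their calculation does not show that this phase beats all the others. We prove that it does. With periodic boundary conditions, the entropy per unit area at any phason strain $E$ satisfies
$$\mathcal S(E)\le \mathcal S(0)\sqrt{\det\big(1-(2-\sqrt3)^2E^2\big)}.$$
We tie the Bethe equations to the spectrum by continuation from a free fermion point, and we construct nearly extremal solutions from a non-linear integral equation. To compare these with all other solutions, we attach to each solution a map into a cone of angle $5\pi/3$ and prove a sharp min-max inequality for its Dirichlet energy.

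## 1 Introduction

### 1.1 The square-triangle tilings

Put $\zeta=e^{i\pi/6}$ and $\omega=\zeta^2$. A *tiling* is an edge-to-edge tiling of $\mathbb C$ by unit squares and unit equilateral triangles which has $0$ as a vertex and whose edge vectors are powers of $\zeta$. An edge is even or odd according to the parity of this power. The edges of a triangle have the same parity, while a square has two edges of each parity.

The vertices lie in $\mathbb Z[\zeta]=\mathbb Z[\omega]\oplus\zeta\mathbb Z[\omega]$, on which we define $(a+\zeta b)^\star=a-\zeta b$. Let $L\subset\mathbb Z[\zeta]$ be a lattice of $\mathbb C$. We write:

- $|L|$ for its covolume;
- $\operatorname{per}(L)$ for the least value of $|\ell_1|+|\ell_2|$ over its bases;
- $\mathcal Z(L)$ for the number of $L$-periodic tilings.

The *phason strain* $E_L$ is the real linear map of $\mathbb C$ such that $E_L\ell=\ell^\star$ for $\ell\in L$.

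The map $\star$ extends affinely to each tile. Its gradient is $+1$ on even triangles, $-1$ on odd triangles, and one of the three reflections $z\mapsto\omega^{2k}\bar z$ on squares. For an $L$-periodic tiling, $E_L$ is the mean of this gradient and, by Stokes' theorem, $\det E_L$ is the mean of its determinant. In particular, $E_L$ is symmetric and $\|E_L\|\le1$.

Zero strain means that each parity of triangles covers a quarter of the area and each orientation of squares a sixth. This is the twelvefold symmetric phase. The entropy at strain $E$ is
$$\mathcal S(E)=\limsup\ \frac{\ln\mathcal Z(L)}{|L|}\qquad\text{as}\quad E_L\to E,\quad \frac{\operatorname{per}(L)}{|L|}\to0 .$$

### 1.2 The random tiling predictions

The entropic explanation of quasicrystals goes back to Elser [7] and Henley [10]. It rests on two hypotheses, see also [16]. The first states that $\mathcal S$ attains its maximum at $E=0$. The second states that $\mathcal S$ falls off quadratically there.

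For dimer models, such statements follow from an explicit and concave entropy [4]. Here the height function $\star$ has two components. Two strains can coexist along a line only if their difference has rank one, so no concavity argument is available.

The square-triangle model is the standard model of dodecagonal quasicrystals [13], and it is still in use in soft matter physics [17]. Widom [18] found its Bethe equations and studied them numerically. Assuming that the roots condense on two arcs with common endpoints, Kalugin [11] obtained the entropy of the twelvefold phase per vertex and per unit area:
$$\sigma=\ln108-2\sqrt3\ln(2+\sqrt3)=0.12005\ldots,\qquad S_*=\frac{2+\sqrt3}{2\sqrt3}\,\sigma=0.12934\ldots$$
His closed formula covers only part of the phase diagram [5], namely the scalar strains, and he also expanded about $E=0$. As far as I know, no argument, even a heuristic one, has excluded a larger entropy elsewhere in the three-dimensional space of strains.

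### 1.3 The predictions in the light of the present results

Set $\kappa=(2-\sqrt3)^2$. The main result is a bound that holds at every strain.

**Theorem 1.1.** *There is an absolute constant $C$ such that, whenever $\mathcal Z(L)>0$,*
$$\ln\mathcal Z(L)\le S_*\,|L|\sqrt{\det(1-\kappa E_L^2)}+C\operatorname{per}(L).$$

The bound is attained at zero strain. This proves the first hypothesis, and the upper bound in the second.

**Theorem 1.2.** *One has $\mathcal S(0)=S_*$. Consequently $\mathcal S(E)\le\mathcal S(0)\big(1-\frac\kappa2\operatorname{tr}E^2\big)$ for every strain, and $E=0$ is the unique global maximiser of $\mathcal S$.*

The value of $\mathcal S(0)$ is due to Widom and Kalugin. The lower bound is proved here so that the comparison does not depend on their assumptions. It follows that the symmetry appears without being imposed.

**Corollary 1.3.** *Let $\Omega_N$ be the set of tilings together with two periods satisfying $|\ell_1-N|\le\sqrt N$ and $|\ell_2-iN|\le\sqrt N$. Then $\ln|\Omega_N|=(S_*+o(1))N^2$. Under the uniform law on $\Omega_N$, for every $\epsilon>0$,*
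$$\mathbb P\big[\operatorname{tr}E^2\ge\epsilon\big]\le\exp\big\{-\big(\tfrac12\kappa S_*\epsilon+o(1)\big)N^2\big\}.$$

### 1.4 The non-linear integral equation approach

The Bethe roots of this model are complex. Faulmann, Göhmann and Kozlowski [8] developed a rigorous method for complex roots in their study of the quantum transfer matrix of the XXZ chain. They replace the Bethe equations by a non-linear integral equation with quantisation conditions, split off its leading part, and solve for the remainder by a fixed point argument. They then identify an eigenvalue by analytic continuation from the free fermion point, where the Bethe Ansatz is complete.

Sections 3 and 4 carry this method over to tilings. The method compares only those solutions that it constructs, whereas Theorem 1.1 concerns all of them. The energy inequality of Sections 5 and 6 supplies the missing comparison.

Section 2 states the spectral results and Sections 3 to 6 prove them. Section 7 deduces the statements above.

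## 2 Main results

### 2.1 The transfer matrix

The additive map $\mathsf p(a+\zeta b)=a+b$ sends triangles to triangles of the lattice $\mathbb Z[\omega]$, and squares to rhombi. Around a vertex the right angles become alternately $\pi/3$ and $2\pi/3$, so the total angle is unchanged.

Label even edges by $0$, odd edges by $1$, and the short diagonals of the rhombi by $2$. Read clockwise, each lattice triangle then carries $000$, $111$ or a rotation of $012$. Such a labelling is a *puzzle* [12]. The construction is a bijection between tilings and puzzles [18, 15, 19]. Its inverse lifts an edge vector $d$ with label $0,1,2$ to $d$, $\zeta d$, $(\omega+\zeta^{-1})d$ respectively.

The allowed labels (left side, right side) of a triangle are as follows.

| horizontal label | upward triangle | downward triangle |
|---|---|---|
| $0$ | $(0,0)$, $(1,2)$ | $(0,0)$, $(2,1)$ |
| $1$ | $(1,1)$, $(2,0)$ | $(1,1)$, $(0,2)$ |
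| $2$ | $(0,1)$ | $(1,0)$ |

Consider a row of period $M$. Let $\eta_x$ be the bottom label of the $x$-th upward triangle, and $\eta'_x$ the top label of the downward triangle on its left. Give weight $g_1$ to each upward triangle $(2,0)$ and weight $g_2$ to each upward triangle $(1,2)$. The entry $T_{\eta\eta'}(g_1,g_2)$ is the total weight of the rows with these labels.

If $\eta$ contains $n_j$ letters $j$, the period of the row lifts to
$$\ell_1=n_0+n_1\zeta+n_2(\omega+\zeta^{-1}).\tag{2.1}$$
The three coefficients are rationally independent, so $T$ preserves the *sector* $(n_0,n_1,n_2)$. In the matrix $e^{h(n_0-n_1)}T(e^h,e^{-h})$, a row has weight $e^h$ per upward triangle $000$ and $e^{-h}$ per upward triangle $111$.

### 2.2 The spectral results

**Proposition 2.1.** *Let $n_0,n_1,n_2\ge1$ and $g_1\neq0$. Put $q_1=(-1)^{n_0-1}g_1^M$ and $q_2=(-1)^{n_2-1}g_2^M$. The eigenvalues of $T$ in this sector are exactly the numbers $\Lambda=(-g_1)^{-n_0}P(0)$, where $P,Q,R$ are monic polynomials of degrees $n_0,n_1,n_2$ such that*
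$$z^M=PQR+q_1Q+q_2P.\tag{2.2}$$

**Theorem 2.2.** *Let $\delta>0$. For all large even $M$ there is a sector with $n_0=n_1$ and $|n_2/M-(2/\sqrt3-1)|<\delta$ in which $T(1,1)$ has an eigenvalue larger than $e^{(\sigma-\delta)M}$.*

**Theorem 2.3.** *There is an absolute constant $C$ such that, for $|h|\le\sigma/3$, every eigenvalue $\Lambda$ of $T(e^h,e^{-h})$ in every sector satisfies*
$$e^{h(n_0-n_1)}|\Lambda|\le C\exp\big(M\sqrt{\sigma^2+4h^2}\big).$$

In both proofs $\sigma$ arises in the form
$$\frac\sigma2=\int_0^\infty\frac{\cosh(r/6)-1}{\sinh r}\,dr.\tag{2.3}$$
Indeed, expanding $1/\sinh r$ turns the integral into $\psi_0(\frac12)-\frac12\psi_0(\frac5{12})-\frac12\psi_0(\frac7{12})$, where $\psi_0$ is the digamma function. Gauss's digamma theorem evaluates this as $\ln(6\sqrt3)-\sqrt3\ln(2+\sqrt3)$.

## 3 An equivalent polynomial equation

### 3.1 The Bethe vectors

Let non-zero numbers $\xi_1,\dots,\xi_{n_0}$ and $\chi_1,\dots,\chi_{n_1}$ solve Widom's equations
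$$\xi_i^M=(-1)^{n_0-1}\prod_j(g_1\xi_i+g_2\chi_j),\qquad\chi_j^M=(-1)^{n_1-1}\prod_i(g_1\xi_i+g_2\chi_j).\tag{3.1}$$
We write the wave function in matrix product form, as in [2]. Take anticommuting generators $a_i$ and anticommuting generators $b_j$, subject to $a_ib_j=(g_1\xi_i+g_2\chi_j)b_ja_i$. Let $\langle X\rangle$ be the coefficient of $b_1\cdots b_{n_1}a_1\cdots a_{n_0}$ in $X$. The elements $\alpha_x=\sum_i\xi_i^xa_i$ and $\beta_x=\sum_j\chi_j^{-x}b_j$ satisfy
$$\alpha_x^2=\beta_x^2=0,\qquad\alpha_x\beta_x=g_1\beta_x\alpha_{x+1}+g_2\beta_{x-1}\alpha_x.\tag{3.2}$$
Set $\gamma_x(0)=\alpha_x$, $\gamma_x(1)=\beta_x$, $\gamma_x(2)=1$, and $\Psi_\eta=\langle\gamma_1(\eta_1)\cdots\gamma_M(\eta_M)\rangle$.

**Lemma 3.1.** *If $n_2\ge1$, then $T\Psi=\xi_1\cdots\xi_{n_0}\Psi$.*

*Proof.* Equations (3.1) say that $\langle\alpha_xX\rangle=\langle X\alpha_{x+M}\rangle$ and $\langle\beta_xX\rangle=\langle X\beta_{x+M}\rangle$. Any $M$ consecutive sites may therefore be used to compute $\Psi$, and we may assume $\eta_0=\eta_M=2$.

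Consider the partial rows that follow the upward triangle at $0$ and end with the upward triangle at $x$, whose right label is $r$. Let $F_x^r$ be the weighted sum of $\gamma_1(\eta_1')\cdots\gamma_x(\eta'_x)$ over these rows, so that $F_0^r=\delta_{r,1}$. Put
$$U_x=F_x^1+F_x^0\alpha_{x+1},\qquad W_x=F_x^1\beta_{x+1}+F_x^2\alpha_{x+1}.$$
By the table, for $\eta_{x+1}=0,1,2$ the triple $(F^0_{x+1},F^1_{x+1},F^2_{x+1})$ equals respectively
$$(U_x,\,0,\,g_2W_x),\qquad(g_1F_x^0\beta_{x+1},\,W_x,\,0),\qquad(0,\,U_x,\,0).$$
We claim that
$$U_x\beta_{x+1}=W_x+g_1F_x^0\beta_{x+1}\alpha_{x+2}.\tag{3.3}$$
By (3.2), this is equivalent to $(F_x^2-g_2F_x^0\beta_x)\alpha_{x+1}=0$. That identity is trivial if $\eta_x=2$. It follows from $\beta_x^2=0$ if $\eta_x=1$. If $\eta_x=0$, it follows from (3.3) at $x-1$ and $\alpha_{x+1}^2=0$. The claim holds by induction.

Hence $U_{x+1}$ equals $U_x\alpha_{x+2}$, $U_x\beta_{x+1}$ or $U_x$ for $\eta_{x+1}=0,1,2$. So $(T\Psi)_\eta=\langle U_{M-1}\rangle$ is obtained from $\Psi_\eta$ by raising the index of each $\alpha$ by one. This multiplies it by $\prod_i\xi_i$. ∎

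### 3.2 Continuation from the free fermion point

*Proof of Proposition 2.1.* Let $d=M!/(n_0!\,n_1!\,n_2!)$. Give degree $k$ to the $k$-th coefficient of each of $P,Q,R$, and degrees $M-n_1$ and $M-n_0$ to $q_1$ and $q_2$. Equation (2.2) then consists of homogeneous relations of degrees $1,\dots,M$. Together with $q_1,q_2$ they vanish only at the origin, so they form a homogeneous system of parameters.

The quotient $\mathcal A$ by these $M$ relations is therefore free of rank $d$ over $\mathbb C[q_1,q_2]$. (Up to signs, it is the quantum cohomology ring of a two-step flag manifold [3].) For fixed $q_1,q_2$, the eigenvalues of multiplication by $P(0)$ on $\mathcal A$ are the values of $P(0)$ at the solutions of (2.2). It thus suffices to prove that
$$\det\big(x-(-g_1)^{n_0}T\big)=\det\big(x-P(0)\,|\,\mathcal A\big).\tag{3.4}$$

At $(g_1,g_2)=(0,1)$, equations (3.1) read $\chi_j^{M-n_0}=(-1)^{n_1-1}$ and $\xi_i^M=(-1)^{n_0-1}\prod_j\chi_j$. Up to order they have $d$ solutions with distinct $\chi_j$ and distinct $\xi_i$, and the Jacobian is invertible at each of them. The corresponding vectors are
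$$\Psi_\eta=\det(\xi_i^{x_k})\det(\chi_j^{-y_l}).$$
Here the $x_k$ are the positions of the letters $0$, and the $y_l$ are the positions of the letters $1$ once the $0$s are deleted. These vectors form a basis, because exterior powers of Vandermonde matrices are invertible.

By the implicit function theorem, the $d$ solutions persist near $(0,1)$ and still give a basis. For $g_1\ne0$, the polynomials $P=\prod(z-g_1\xi_i)$ and $Q=\prod(z+g_2\chi_j)$ have simple and disjoint zeros. By (3.1), $z^M-q_1Q-q_2P$ vanishes at all of them. We obtain $d$ distinct solutions of (2.2), so Lemma 3.1 gives (3.4) on an open set. Both sides of (3.4) are polynomials in $g_1,g_2$, so it holds everywhere. ∎

## 4 The non-linear problem: existence of solutions

### 4.1 The integral equation and the quantisation conditions

Let $g_1=g_2=1$ and $n_2=2n$, and let $n_0=n_1=M/2-n$ be even. Then $q_1=q_2=-1$. For $\mathbf x\in(-1,1)^n$ define $p$, $c>0$ and $R$ by
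$$p(t)=t^M\prod_j\frac{t^2-x_j^2}{1-x_j^2},\qquad c^{M+2n}\prod_j(1-x_j^2)=1,\qquad R(z)=\prod_j(z^2+c^2x_j^2).$$
Thus $z^MR(z)=p(t)$ at $z=ict$.

Suppose that $1+p>0$ on $\mathbb R$. Then $1+z^MR=A(z)A(-z)$, where $A$ is real and monic with all its zeros in $\operatorname{Re}z<0$, and $A(0)=1$. The argument $\Theta(x)$ of $A(icx)$ is odd and strictly increasing. By Schwarz's formula,
$$\Theta(x)=\frac1\pi\,\mathrm{PV}\!\int_0^\infty\ln\big(1+p(t)\big)\frac{x\,dt}{t^2-x^2}.\tag{4.1}$$
We couple this equation to the quantisation conditions
$$\Theta(x_j)=2\pi\big(I_j+\tfrac12\big),\qquad\text{with integers }0\le I_1<\dots<I_n.\tag{4.2}$$
If they hold, the $x_j$ are positive and distinct, and $A=-1$ at the zeros of $R$. Then $P=(A+1)/R$ and $Q(z)=P(-z)$ satisfy $(PR-1)(QR-1)=1+z^MR$, which is (2.2). By Proposition 2.1, $T(1,1)$ has the eigenvalue
$$\Lambda=2c^{-2n}\prod_jx_j^{-2}.\tag{4.3}$$

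### 4.2 The leading order

For a measure $\mu$ of mass $|\mu|$, put
$$U_\mu(t)=\ln|t|+\int\ln\frac{|t^2-x^2|}{1-x^2}\,d\mu(x),\qquad N_\mu(x)=\frac1{2\pi^2}\int_1^\infty U_\mu(t)\frac{x\,dt}{t^2-x^2}.$$
On $(-1,1)$ the derivative $N'_\mu$ increases with $\mu$, and $N_0'\ge1/(2\pi^2)$. The limits of $\ln c$ and $M^{-1}\ln\Lambda$ are described by
$$j(\mu)=-\frac{\int\ln(1-x^2)\,d\mu}{1+2|\mu|},\qquad\lambda(\mu)=-\int\ln x^2\,d\mu-2|\mu|\,j(\mu).$$

**Lemma 4.1.** *There are absolutely continuous positive measures $\mu$, each supported on an interval $[0,b]$ with $b<1$, such that $\mu\le dN_\mu$ and $U_\mu<0$ on $[0,1)$. They can be chosen with $\lambda(\mu)$ arbitrarily close to $\sigma$ and $2|\mu|$ arbitrarily close to $2/\sqrt3-1$.*

*Proof.* Write $x=\tanh(r/2)$ with $r>0$, and set
$$d\mu_*=\frac{\sinh(r/6)}{\pi\sqrt3\,\sinh r}\,dr,\qquad dm=\frac{\sinh(r/2)}{\sinh r}\,dr=\frac{dx}{\sqrt{1-x^2}},\qquad J(r)=\int_r^\infty\frac{\cosh(s/6)}{\sinh s}\,ds.$$
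The measure $\mu_*$ is Kalugin's solution in the present variables.

The map $t=\tanh(s/2)$ sends the strip $0<\operatorname{Im}s<\pi$ onto the upper half-plane. On this strip consider
$$G_1(s)=-\frac2{\sqrt3}\int_s^{+\infty}\frac{\cosh((s'-i\pi)/6)}{\sinh s'}\,ds',\qquad G_2(s)=\frac{4i}{\sqrt3}\int_s^{+\infty}\frac{\sinh(s'/6)}{\sinh s'}\,ds'.$$
Their real parts are invariant under $t\mapsto-\bar t$ and grow logarithmically in $t$. Their boundary values are as follows.

- At $t=\tanh(r/2)$ one has $\operatorname{Re}G_1=-J(r)$, $d\operatorname{Im}G_1=-\pi\,d\mu_*$, $\operatorname{Re}G_2=0$ and $d\operatorname{Im}G_2=-4\pi\,d\mu_*$.
- At $t=\coth(r/2)$ one has $G_1=\operatorname{Re}G_2=\frac2{\sqrt3}J(r)$.

Also, $G_1-\ln t$ is bounded near $t=0$. Extend $\operatorname{Re}G_1$ evenly to the lower half-plane. It has the same Laplacian as $U_{\mu_*}$, and both functions vanish at $t=1$, so they are equal. Schwarz's formula for $G_2$ then gives $dN_{\mu_*}=d\mu_*$.

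By (2.3), $J(r)=-\ln\tanh(r/2)+\sigma/2+o(1)$ as $r\to0$. Letting $t\to\infty$ in $U_{\mu_*}$ gives $1+2|\mu_*|=2/\sqrt3$ and $j(\mu_*)=\sigma/2$. Letting $t\to0$ gives $j(\mu_*)-\lambda(\mu_*)=-\sigma/2$. Hence $\lambda(\mu_*)=\sigma$.

We now truncate $\mu_*$. The arcsine measure $m$ contributes $0$ to $U$ on $[0,1]$ and $\pi\operatorname{arcosh}t$ on $[1,\infty)$. Its contribution to $dN$ is therefore $m/4$. For $r_0>0$ let
$$\epsilon=\frac{\sinh(r_0/6)}{\pi\sqrt3\,\sinh(r_0/2)}\le\frac{e^{-r_0/3}}{\pi\sqrt3},\qquad\mu_*-\epsilon m=\mu-\mu^-.$$
The positive part $\mu$ lives on $r\le r_0$ and the negative part $\mu^-$ on $r\ge r_0$. On the support of $\mu$, monotonicity gives $dN_\mu\ge\mu_*-\epsilon m/4\ge\mu$.

Let $t=\tanh(r/2)$ and $x=\tanh(r'/2)$ with $r\le r_0\le r'$. Then $\ln\frac{x^2-t^2}{1-x^2}\le\ln\frac{1-t^2}{1-x^2}\le r'-r$. Consequently
$$U_\mu(t)\le-J(r)+\epsilon\int_{r_0}^\infty(r'-r)e^{-r'/2}\,dr'\le\Big(-\frac65+\frac4{\pi\sqrt3}\Big)e^{-5r/6}<0.$$
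Beyond $b=\tanh(r_0/2)$, the function $U_\mu$ increases and vanishes at $1$. Finally, $\mu$ increases to $\mu_*$ as $r_0\to\infty$. ∎

### 4.3 The fixed point

*Proof of Theorem 2.2.* Fix $\mu$ as in Lemma 4.1, and fix $b<b'<b''<1$. Constants may depend on these choices. Choose $n\in(M|\mu|-2,M|\mu|]$ with $M/2-n$ even. Define $x_j^0$ by $M\mu([0,x_j^0])=j$, and set $I_j=\lfloor MN_\mu(x_j^0)\rfloor$. These integers are strictly increasing, since $\mu\le dN_\mu$.

Let $\mathcal B$ be the cube $\|\mathbf x-\mathbf x^0\|_\infty\le M^{-2/3}$, and let $\mu_{\mathbf x}=M^{-1}\sum_j\delta_{x_j}$. Then $|p|=\exp(MU_{\mu_{\mathbf x}})$, and $\mu_{\mathbf x}\to\mu$ weakly, uniformly on $\mathcal B$.

By upper semicontinuity of the logarithm, $p$ is exponentially small on $[-b'',b'']$. By Markov's inequality, so is $p'$. For $t\ge b''$ one has $p>0$ and $U'_{\mu_{\mathbf x}}\ge1/t$, whence
$$\big|\ln(1+p)-M\max(U_{\mu_{\mathbf x}},0)\big|\le e^{-M|\ln t|}.$$
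Thus $1+p>0$ on $\mathbb R$, and (4.1) gives $\Theta/(2\pi M)=N_{\mu_{\mathbf x}}+O(M^{-2})$ on $[-b',b']$.

Put $F_j(\mathbf x)=N_{\mu_{\mathbf x}}(x_j)-(I_j+\frac12)/M$. Then $\|F(\mathbf x^0)\|_\infty=O(1/M)$, and the second differential of $F$ is bounded in the maximum norm. The Jacobian $\mathsf J$ of $F$ at $\mathbf x=\mathbf x^0$ satisfies
$$\mathsf J_{jk}(1-x_k^2)=\delta_{jk}(1-x_j^2)N'_{\mu_{\mathbf x}}(x_j)+\frac1{\pi^2M}\int_1^\infty\frac{x_j}{t^2-x_j^2}\,\frac{x_k}{t^2-x_k^2}\,(t^2-1)\,dt.$$
The first matrix on the right is diagonal and uniformly positive. The second is positive semidefinite, with entries $O(1/M)$. Hence $\mathsf J^{-1}$ is bounded on $\ell^2$. If $\mathsf J\mathbf d=\mathbf e$, it follows first that $M^{-1}\sum_k|d_k|\le C\|\mathbf e\|_\infty$, and then, row by row, that $\|\mathbf d\|_\infty\le C\|\mathbf e\|_\infty$.

The continuous map
$$\mathbf x\longmapsto\mathbf x-\mathsf J^{-1}\Big(\frac{\Theta(x_j)}{2\pi M}-\frac{I_j+1/2}{M}\Big)_{j=1}^n$$
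therefore sends $\mathcal B$ to within $O(1/M)$ of $\mathbf x^0$. By Brouwer's theorem it has a fixed point, which solves (4.2). Formula (4.3) and the lower semicontinuity of $-\ln x^2$ give $\liminf M^{-1}\ln\Lambda\ge\lambda(\mu)$. ∎

## 5 The energy of an arbitrary solution

In this section $g_1=e^h$, $g_2=e^{-h}$ and $n_0,n_1,n_2\ge1$. The triple $(P,Q,R)$ is any solution of (2.2) with $\Lambda\neq0$. We put $\lambda=M^{-1}\ln|\Lambda|$ and $\nu_j=n_j/M$. All constants in terms $O(1/M)$ are absolute.

### 5.1 Five Green functions

Define
$$Y_0=\frac{z^MR}{q_1q_2},\quad Y_1=-1-\frac{PR}{q_1},\quad Y_2=-\frac{q_2P}{z^M},\quad Y_3=-\frac{q_1Q}{z^M},\quad Y_4=-1-\frac{QR}{q_2}.$$
Equation (2.2) gives the pentagon recurrence
$$Y_{j-1}Y_{j+1}=1+Y_j,\qquad j\in\mathbb Z/5.\tag{5.1}$$
We work on the cylinder with coordinates $z=e^{\tau+i\theta}$. The functions $v_j=M^{-1}\max(\ln|Y_j|,0)$ are Lipschitz and subharmonic on it.

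Multiplying (2.2) over the zeros of $P$, and then over those of $Q$, gives $|q_1|^{-n_0}|P(0)|^M=|q_2|^{-n_1}|Q(0)|^M$. Up to exponentially small terms we therefore have
$$\begin{aligned}\tau\to+\infty:&\quad v_0=(1+\nu_2)\tau,\quad v_1=(\nu_0+\nu_2)\tau-h,\quad v_4=(\nu_1+\nu_2)\tau+h,\\ \tau\to-\infty:&\quad v_2=|\tau|+\lambda+(\nu_0-1)h,\quad v_3=|\tau|+\lambda+(1-\nu_1)h.\end{aligned}\tag{5.2}$$
The functions not listed tend to constants.

Call $f$ *admissible* if it is a fixed continuous, positively homogeneous, piecewise linear function of $\mathbf v=(v_0,\dots,v_4)$. Such a function is a difference of two maxima of linear forms. After adding a multiple of $\sum_jv_j$ to both, these forms have non-negative coefficients. So $f$ is a difference of subharmonic functions whose slopes at the two ends are bounded. The measure $\mu_f=\Delta f/2\pi$ thus has total variation $O(1)$.

Moreover, $f=a_f^\pm|\tau|+c_f^\pm$ as $\tau\to\pm\infty$, up to a remainder that decays exponentially together with its gradient. Define the renormalised Dirichlet form
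$$\mathcal E(f,g)=\lim_{H\to\infty}\Big\{\frac1{2\pi}\int_{|\tau|<H}\nabla f\cdot\nabla g\;d\tau\,d\theta-\frac1H\sum_\pm(fg)(\pm H,0)\Big\}.$$
Green's formula gives
$$\mathcal E(f,g)=-\int f\,d\mu_g-\sum_\pm a_f^\pm c_g^\pm.\tag{5.3}$$
In particular, replacing either argument by an admissible function at uniform distance $O(1/M)$ changes $\mathcal E$ by $O(1/M)$.

**Lemma 5.1.** *Let $y=\frac12(v_3+v_4-v_1-v_2)$. Then*
$$\tfrac12\sum_j\mathcal E(v_j,v_j)=-\lambda,\qquad\mathcal E(v_0,v_0)=0,\qquad\mathcal E(y,v_0)=-(1+\nu_2)h+O(1/M).$$

*Proof.* Each $v_j$ vanishes on the support of $\mu_{v_j}$. So (5.2) and (5.3) give the first two identities, and also $\mathcal E(y,v_0)=-\int y\,d\mu_{v_0}$.

The measure $\mu_{v_0}$ has mass $1+\nu_2$, and $Y_0$ maps it to a uniform measure on the unit circle. Where $|Y_0|=1$, relation (5.1) gives $|Y_2|=|1+Y_1|$, $|Y_3|=|1+Y_4|$ and $|Y_1Y_4|=|1+Y_0|$. Hence
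$$\big|My-\ln|Y_4|\big|\le\ln2+\big|\ln|1+Y_0|\big|.$$
The right side has bounded integral against $\mu_{v_0}$.

Next, $\int\ln|z-z_0|\,d\mu_{v_0}(z)=v_0(z_0)$ by (5.2). This vanishes at each zero $z_0$ of $Y_4$, since $Y_0(z_0)=-1$. The leading coefficient of the polynomial $Y_4$ has modulus $e^{Mh}$. So $\int\ln|Y_4|\,d\mu_{v_0}=(1+\nu_2)Mh$. ∎

### 5.2 A family of maps into a cone

Let $e_k\in\mathbb R^5$ have entries $1$ in positions $k+2$ and $k+3$, and entries $0$ elsewhere. Let $\mathcal C$ be the union of the five sectors spanned by $e_k$ and $e_{k+1}$. This is the familiar tropical form of (5.1), see for instance [9]. In the metric $\frac12\sum_jdv_j^2$, the $e_k$ are unit vectors and each sector has angle $60^\circ$. So $\mathcal C$ is a flat cone of angle $300^\circ$.

**Lemma 5.2.** *The map $\mathbf v$ stays within distance $O(1/M)$ of $\mathcal C$.*

*Proof.* At a given point, let $|Y_k|=m$ be the largest of the five moduli. The claim is clear if $m\le2$. Otherwise (5.1) gives $|Y_{k\pm2}|\le2$ and $m/2\le|Y_{k-1}Y_{k+1}|\le2m$, and therefore $|Y_{k\pm1}|\ge1/2$. Up to $O(1/M)$, we thus have $v_{k\pm2}=0$ and $v_k=v_{k-1}+v_{k+1}$. These equations describe one of the sectors. ∎

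Put $u=v_0-\min(v_2,v_3)$. The pair $(u,y)$ is linear on each sector. It sends $e_0,\dots,e_4$ to
$$(-1,0),\quad(0,1),\quad(1,\tfrac12),\quad(1,-\tfrac12),\quad(0,-1),$$
so it is a global coordinate system on $\mathcal C$. The region $u\ge0$ is a Euclidean half-plane with complex coordinate $\frac{\sqrt3}2u+iy$. The argument of this coordinate extends to a polar angle $\vartheta$ on $\mathcal C$, defined modulo $300^\circ$. The vector $e_0$ has angle $-150^\circ$.

Let $w$ be the map into $\mathcal C$ that has the same coordinates $(u,y)$ as $\mathbf v$. Its components are admissible, and $w_0=u_+=\max(u,0)$. Lemma 5.2 gives $w=\mathbf v+O(1/M)$. For maps into $\mathcal C$, write $\mathcal E(\psi)=\frac12\sum_j\mathcal E(\psi_j,\psi_j)$.

For $|\varphi|\le80^\circ$, let $S_\varphi$ be the identity on $u\le0$ and the shear $(u,y)\mapsto(c_1u,\,y+c_2u)$ on $u\ge0$, where
$$\tfrac{\sqrt3}2(1+\nu_2)c_1=\cos\varphi,\qquad(1+\nu_2)c_2=\sin\varphi-\tfrac12(\nu_1-\nu_0).$$
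By (5.2), the map $\psi_\varphi=S_\varphi\circ w$ escapes with unit speed at both ends. Its direction is $-150^\circ$ at $\tau=-\infty$ and $\varphi$ at $\tau=+\infty$.

**Proposition 5.3.** *Uniformly in $\varphi$, one has $\mathcal E(\psi_\varphi)=-\lambda-h(\nu_0-\nu_1)-2h\sin\varphi+O(1/M)$.*

*Proof.* The metric on $u\ge0$ is $\frac34du^2+dy^2$. Hence
$$\mathcal E(\psi_\varphi)=\mathcal E(w)+2c_2\,\mathcal E(y,u_+)+\big(c_2^2+\tfrac34(c_1^2-1)\big)\mathcal E(u_+,u_+).$$
Replace $w$ by $\mathbf v$ and $u_+$ by $v_0$, and apply Lemma 5.1. ∎

## 6 The min-max inequality

The energy of a single map into $\mathcal C$ is not bounded from below, because the map can avoid the apex. The family $\psi_\varphi$, however, has to sweep across the apex. We now bound the cost of doing so. Throughout, $z\cdot z'=\operatorname{Re}(z\bar z')$, and $\|f\|^2=\sum_k|k|\,|\hat f_k|^2$ for functions on the circle.

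### 6.1 An inequality on the circle

**Lemma 6.1.** *Let $\Gamma$ be a continuous function on the circle, with mean $m$, whose values lie on the two rays of arguments $\pm5\pi/12$. There is $a'\in[-\pi/12,\pi/12]$ such that*
$$(e^{ia'}\cdot m)^2\le\tfrac\sigma2\cos(2a')\,\|\Gamma\|^2.$$

*Proof.* Let $F$ be holomorphic in the unit disc, with $\operatorname{Re}F(0)=0$. We take $\operatorname{Im}F$ to be the Poisson integral of the function equal to $-\pi/12$ where $\operatorname{Im}\Gamma>0$, and to $\pi/12$ elsewhere. Write $F(0)=ia'$.

The functions $e^{\pm F}$ take values in a sector of angle $\pi/6$, so they belong to the Hardy space $H^2$. The boundary function $K=e^F+e^{-\bar F}$ has mean $2e^{ia'}$, and $K\cdot\Gamma=0$ almost everywhere. Parseval's identity and the Cauchy–Schwarz inequality give $(e^{ia'}\cdot m)^2\le B\|\Gamma\|^2$, where
$$B=\sum_{k\ne0}\frac{|\hat K_k|^2}{4|k|}=\frac1\pi\int_{|z|<1}\sinh^2(\operatorname{Re}F)\,\frac{d^2z}{|z|^2}.$$
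If $F$ is constant, then $B=0$. Otherwise $6F$ is subordinate to a conformal map of the disc onto the strip $|\operatorname{Im}s|<\pi/2$ that sends $0$ to $it_0$, where $t_0=6a'$. By Littlewood's theorem [6], subordination does not increase the circular means of a subharmonic function. We may therefore replace $6F$ by this conformal map.

Its inverse is $z=\sinh\frac{s-it_0}2\big/\cosh\frac{s+it_0}2$. With $s=x+it$,
$$\Big|\frac{d\ln z}{ds}\Big|^2=\frac{\cos^2t_0}{\big(\cosh x-\cos(t-t_0)\big)\big(\cosh x+\cos(t+t_0)\big)}.$$
This is invariant under $t\mapsto\pi-t$, so the integral over $t$ reduces to a convolution of two Poisson kernels. We obtain
$$B\le\int_0^\infty\frac{2\sinh^2(x/6)}{\sinh x\cosh x}\cdot\frac{\cos^2t_0\,\cosh^2x}{\sinh^2x+\cos^2t_0}\,dx.$$
The first factor has integral $\sigma/2$ by (2.3). The second is at most $1-\sin^2t_0\tanh^2x$. Since $\sinh(x/6)\ge x/6$ and $\int_0^\infty x^2\sinh x\cosh^{-3}x\,dx=\ln2$,
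$$B\le\frac\sigma2-\frac{\ln2}{18}\sin^2(6a')\le\frac\sigma2-\frac{a'^2}2\le\frac\sigma2\cos2a'.\qquad∎$$

### 6.2 Symmetrisation of a sweep-out

**Proposition 6.2.** *Let $\psi_\varphi$, $|\varphi|\le80^\circ$, be maps from the cylinder to $\mathcal C$ that are jointly locally Lipschitz in $(\varphi,\tau,\theta)$. Assume that $\psi_\varphi$ has polar coordinates $(|\tau|,-150^\circ)$ for $\tau\le-H$ and $(\tau,\varphi)$ for $\tau\ge H$. Then*
$$\sup_\varphi\Big\{\mathcal E(\psi_\varphi)+\sigma\max\big(\cos\varphi,\tfrac14\big)\Big\}\ge0.$$

*Proof.* Fix $0<\epsilon<1/2$. The errors $O(\epsilon)$ below are uniform in $\varphi$. Let $(\rho,\vartheta)$ be the polar coordinates of $\psi_\varphi$. Put $r_0(\theta)=\min_\tau\rho(\tau,\theta)$ and $a=-\varphi/2$.

**Step 1: a surface of about half the area.** This step is a form of circular symmetrisation [14]. Let $\chi$ be smooth and non-decreasing, equal to $0$ below $1-\epsilon$ and to $1$ above $1$. For $r\ge\epsilon$ define
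$$f(r,\theta)=\frac12\int\chi(\rho/r)\,\vartheta_\tau\,d\tau .$$
The form $\chi(\rho/r)\,d\vartheta$ has compact support and differential $d\chi\wedge d\vartheta$. With $k=\rho r^{-2}\chi'(\rho/r)$, it follows that
$$2f_r=-\int k\,\vartheta_\tau\,d\tau,\qquad2f_\theta=\int k\,\frac r\rho\,(\rho_\theta\vartheta_\tau-\rho_\tau\vartheta_\theta)\,d\tau.$$
So $f$ is Lipschitz. It vanishes for $r\ge r_1$, where $r_1>H$ can be taken independent of $\epsilon$ and $\varphi$.

On the support of $k$ one has $1\le r/\rho\le(1-\epsilon)^{-1}$, and $\int k\,dr\le1$. If $(1-\epsilon)r\ge r_0$, then $\chi(\rho/r)$ passes from $1$ to $0$ and back as $\tau$ increases. In that case $\int k\frac r\rho|\rho_\tau|\,d\tau\ge2$. Minkowski's inequality now gives
$$2\sqrt{1+r^2|\nabla f|^2}\le(1-\epsilon)^{-2}\int k\,\mathcal J\,d\tau+2\cdot\mathbf 1_{(1-\epsilon)r<r_0},\tag{6.1}$$
where
$$\mathcal J=\sqrt{\rho_\tau^2+\rho^2\vartheta_\tau^2+\rho^2(\rho_\theta\vartheta_\tau-\rho_\tau\vartheta_\theta)^2}\le\tfrac12\big(|\nabla\psi_\varphi|^2+1\big).$$
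The last inequality holds because $\mathcal J$ is the area element of the map $(\psi_\varphi,\theta)$.

Let $\alpha$ be $f+a$ truncated to $[-75^\circ,75^\circ]$. On $\mathcal W=\{r\ge\max(r_0(\theta),\epsilon)\}$ put $X=(r-\epsilon)e^{i\alpha}$. The surface $(X,\theta)$ has metric $dr^2+d\theta^2+(r-\epsilon)^2d\alpha^2$. Its area element is at most $\sqrt{1+r^2|\nabla f|^2}$.

Let $\mathsf A$ be the area of its part $r\le r_1$. When (6.1) is integrated over this part, only $|\tau|\le r_1$ contributes. We find
$$\mathsf A/\pi-2r_1\le\tfrac12\mathcal E(\psi_\varphi)+O(\epsilon).\tag{6.2}$$

If $r_0(\theta)\ge\epsilon$, then $2f(r_0,\theta)$ is the total turning of the curve $\psi_\varphi(\cdot,\theta)$. It belongs to $\varphi+150^\circ+300^\circ\mathbb Z$. Hence the boundary value of $X$ is
$$\Gamma(\theta)=(r_0(\theta)-\epsilon)_+\,e^{\pm5\pi i/12}.$$
The sign is locally constant in $(\varphi,\theta)$ where $r_0>0$.

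**Step 2: the choice of $\varphi$.** The mean $\bar\Gamma=\frac1{2\pi}\int\Gamma\,d\theta$ is continuous in $\varphi$. Write $\bar\Gamma=|\bar\Gamma|e^{ib}$ with $|b|\le75^\circ$, taking $b=-a$ if $\bar\Gamma=0$. The function $\operatorname{Im}(e^{ia}\bar\Gamma)$ either vanishes somewhere or has constant sign. We can therefore fix $\varphi$ such that one of the following holds:

- (i) $b=-a$;
- (ii) $a=40^\circ$ and $b<-40^\circ$, or else $a=-40^\circ$ and $b>40^\circ$.

**Step 3: isothermal coordinates.** The metric of the surface is measurable, uniformly comparable to the flat one, and flat for $r\ge r_1$. The domain $\mathcal W$ is bi-Lipschitz to a half-cylinder. By the measurable Riemann mapping theorem [1], there is a quasiconformal homeomorphism from a half-cylinder $\{\tau'\ge0\}$ onto $\mathcal W$ that is conformal for this metric.

This map is holomorphic near infinity, so $r+i\theta=\tau'+i\theta'+\mathrm{const}+O(e^{-\tau'})$ there. Put $\phi=X-e^{ia}\tau'$ and $\beta=\theta-\theta'$. Regard $\Gamma$ as a function of $\theta'$, and let $m$ be its mean.

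In conformal coordinates the area is half the Dirichlet integral of $(X,\theta)$. Expanding this integral gives
$$\mathsf A/\pi-2(r_1-\epsilon)=\frac1{2\pi}\int\big(|\nabla\phi|^2+|\nabla\beta|^2\big)-2e^{ia}\cdot m.$$
By Dirichlet's principle, the right side is at least
$$\mathcal Q=\|\Gamma\|^2+\|\beta\|^2-2e^{ia}\cdot m,$$
where $\beta$ now denotes its boundary value.

**Step 4: the lower bound.** One has $\bar\Gamma-m=\frac1{2\pi}\int\Gamma\,d\beta$. Since $\Gamma$ is continuous and $\beta$ has bounded variation, Fejér summation gives $|\bar\Gamma-m|\le\|\Gamma\|\,\|\beta\|$. Hence every $\xi\in\mathbb C$ with $\xi\cdot\bar\Gamma\le0$ satisfies
$$\mathcal Q\ge(1-|\xi|^2)\|\Gamma\|^2-2(e^{ia}-\xi)\cdot m.$$
If $\cos(a-b)\le0$, the choice $\xi=e^{ia}$ gives $\mathcal Q\ge0$.

Otherwise $|b|<50^\circ$ and $|a+b|<10^\circ$ in both cases of Step 2. Take $a'$ from Lemma 6.1, and set
$$\xi=e^{ia}-te^{ia'},\qquad t=\frac{\cos(a-b)}{\cos(a'-b)}>0.$$
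Then $\xi\cdot\bar\Gamma=0$ and $1-|\xi|^2=t\cos(a+b-2a')/\cos(a'-b)>0$. We apply Lemma 6.1 and minimise over $\|\Gamma\|$. This gives
$$\mathcal Q\ge-\frac\sigma2\cdot\frac{\cos(2a')\cos(a-b)}{\cos(a+b-2a')}.$$
In case (i) the last fraction equals $\cos\varphi$. In case (ii) it is at most $\cos80^\circ/\cos40^\circ<1/4$. We combine this with (6.2) and let $\epsilon\to0$. ∎

### 6.3 Proof of Theorem 2.3

Suppose first that some $n_j$ vanishes. We read the following from the table.

- If $n_2=0$, the upward triangles of a row are either all in $\{(0,0),(2,0)\}$ or all in $\{(1,1),(1,2)\}$.
- If $n_1=0<n_2$, an upward triangle $(1,2)$ can only be followed by another one, so none occurs.
- If $n_0=0<n_2$, an upward triangle $(2,0)$ can only be preceded by another one, so none occurs.

In each case a word supports at most two rows. Hence $e^{h(n_0-n_1)}|\Lambda|\le2e^{|h|M}$, which suffices.

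In the other sectors, Proposition 2.1 provides a solution of (2.2), and Section 5 provides the maps $\psi_\varphi$. We first straighten their ends. Near each end, $\psi_\varphi$ lies in a flat convex sector and has the form $e|\tau|+\phi$ with $|e|=1$. The part $|\tau|\ge\tau_0$ of this end contributes to $\mathcal E$ the amount
$$\frac1{2\pi}\int|\nabla\phi|^2-2e\cdot\bar\phi-\tau_0,$$
where $\bar\phi$ is the mean of $\phi$ on the circle $|\tau|=\tau_0$. Cutting $\phi$ off linearly on $H/2\le|\tau|\le H$ therefore changes $\mathcal E$ by $o(1)$ as $H\to\infty$, uniformly in $\varphi$.

Propositions 6.2 and 5.3 now give
$$\lambda+h(\nu_0-\nu_1)\le\sup_\varphi\Big\{\sigma\max\big(\cos\varphi,\tfrac14\big)-2h\sin\varphi\Big\}+O(1/M).$$
Since $\sigma/4+2|h|<\sigma$, the supremum is at most $\sqrt{\sigma^2+4h^2}$. ∎

## 7 The entropy

### 7.1 Passing to a sublattice

**Lemma 7.1.** *If $L'\subset L$ has index $k$, then $\mathcal Z(L')\ge\big(e^{-C\operatorname{per}(L)}\mathcal Z(L)\big)^k$.*

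*Proof.* Assume $\mathcal Z(L)>0$, and take a shortest basis $\ell_1,\ell_2$. Since $\|E_L\|\le1$, there are lattice paths from $0$ to $\mathsf p(\ell_1)$ and $\mathsf p(\ell_2)$ with $O(\operatorname{per}(L))$ edges. At least $e^{-C\operatorname{per}(L)}\mathcal Z(L)$ of the puzzles agree on these paths.

The paths generate the homology of the torus $\mathbb C/\mathsf p(L)$, so each component of their complement lifts homeomorphically to the plane. One lift of each component gives a fundamental domain. Its $k$ translates modulo $\mathsf p(L')$ can be filled independently by the selected puzzles. The periods of the resulting tilings are read along the paths, so these tilings are $L'$-periodic. ∎

### 7.2 Proof of Theorem 1.1

Write $E=E_L$. In one period, let $V$ be the number of vertices, and let $2D$ be the number of even triangles minus the number of odd ones. Summing angles shows that $V$ is the number of squares plus half the number of triangles. By Section 1.1, the squares cover a fraction $\frac12(1-\det E)$ of the area, and the fractions covered by even and odd triangles differ by $\frac12\operatorname{tr}E$. Therefore
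$$V=\frac{2+\sqrt3}{2\sqrt3}(1+\kappa\det E)\,|L|,\qquad D=\frac{\operatorname{tr}E}{\sqrt3}\,|L|.\tag{7.1}$$
Every edge borders one upward and one downward triangle. Counting the edges with each label shows that half of the triangles $000$ point upward, and likewise for $111$.

Let $M$ be a multiple of $V$. The lattice $\mathsf p(L)$ has index $V$ in $\mathbb Z[\omega]$, so it contains $M\mathbb Z[\omega]$. Let $L'\subset L$ be the corresponding sublattice, of index $M^2/V$. For $|h|\le\sigma/3$, Theorem 2.3 gives
$$\mathcal Z(L')\,e^{hDM^2/V}\le\sum_{\text{sectors}}\operatorname{tr}\big(e^{h(n_0-n_1)}T(e^h,e^{-h})\big)^M\le(3C)^Me^{M^2\sqrt{\sigma^2+4h^2}}.$$
We apply Lemma 7.1 and let $M\to\infty$:
$$\ln\mathcal Z(L)\le V\sqrt{\sigma^2+4h^2}-hD+C\operatorname{per}(L).$$
Take $h=\sigma D\big/\big(4\sqrt{V^2-D^2/4}\big)$, which is allowed because $|D|\le V$. The first two terms become $\sigma\sqrt{V^2-D^2/4}$. By (7.1) this equals
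$$S_*|L|\sqrt{(1+\kappa\det E)^2-\kappa(\operatorname{tr}E)^2}=S_*|L|\sqrt{\det(1-\kappa E^2)}.\qquad∎$$

### 7.3 Proof of Theorem 1.2 and Corollary 1.3

Take the sector and the eigenvalue $\Lambda$ given by Theorem 2.2. There are arbitrarily large $K$ such that $\operatorname{tr}T^K\ge(\Lambda/2)^K$ in this sector. The trace counts tilings with $MK$ vertices per period. Their first period is (2.1), and their second takes at most $(K+1)^2$ values. Hence some lattice $L$ satisfies
$$\ln\mathcal Z(L)\ge(\sigma-2\delta)V,\qquad\operatorname{per}(L)=O(M+K),$$
provided that $M$ and $K$ are large.

For $n_0=n_1$, the vector $\ell_1^\star=n_0-n_1\zeta+n_2(\omega-\zeta^{-1})$ vanishes exactly at $n_2/M=2/\sqrt3-1$. Thus $|\det E_L|\le|\ell_1^\star|/|\ell_1|=O(\delta)$. By (7.1), $\ln\mathcal Z(L)\ge(S_*-O(\delta))|L|$.

Let $\delta\to0$, with $M,K\to\infty$. Theorem 1.1 then forces $E_L\to0$, so $\mathcal S(0)=S_*$. The inequality $\sqrt{\det(1-\kappa E^2)}\le1-\frac\kappa2\operatorname{tr}E^2$ completes the proof of Theorem 1.2.

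For the corollary, fix one of the lattices $L$ just constructed. For large $N$ it contains a pair of periods of the required kind. Lemma 7.1, followed by $\delta\to0$, gives $\liminf N^{-2}\ln|\Omega_N|\ge S_*$.

Conversely, every period satisfies $|\ell^\star|\le|\ell|$, and $x\mapsto(x,x^\star)$ embeds $\mathbb Z[\zeta]$ as a lattice in $\mathbb C^2$. So only $O(N^8)$ pairs of periods occur in $\Omega_N$. Summing Theorem 1.1 over all these pairs, and then over those with $\operatorname{tr}E^2\ge\epsilon$, proves both claims. ∎

## Conclusion

For squares and triangles, entropy alone selects the twelvefold symmetric phase, and every other strain loses an amount at least quadratic in $E$. The upper bound makes no assumption on the location of the Bethe roots.

The results have two limits. They concern periodic boundary conditions only. Also, the coefficient $\kappa$ gives a lower bound for the phason stiffness, not its exact value.

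## References

[1] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960), 385.

[2] F. C. Alcaraz, M. J. Lazo, *The Bethe ansatz as a matrix product ansatz*, J. Phys. A 37 (2004), L1.

[3] A. Astashkevich, V. Sadov, *Quantum cohomology of partial flag manifolds*, Comm. Math. Phys. 170 (1995), 503.

[4] H. Cohn, R. Kenyon, J. Propp, *A variational principle for domino tilings*, J. Amer. Math. Soc. 14 (2001), 297.

[5] J. de Gier, B. Nienhuis, *On the integrability of the square-triangle random tiling model*, arXiv:solv-int/9611005.

[6] P. L. Duren, *Theory of $H^p$ Spaces*, Academic Press, 1970, Chapter 1.

[7] V. Elser, *Comment on "Quasicrystals: a new class of ordered structures"*, Phys. Rev. Lett. 54 (1985), 1730.

[8] S. Faulmann, F. Göhmann, K. K. Kozlowski, *Low-temperature spectrum of the quantum transfer matrix of the XXZ chain in the massless regime*, Probab. Math. Phys. 6 (2025), 1507.

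[9] M. Gross, P. Hacking, S. Keel, *Mirror symmetry for log Calabi–Yau surfaces I*, Publ. Math. IHÉS 122 (2015), 65.

[10] C. L. Henley, *Random tiling models*, in *Quasicrystals: The State of the Art*, World Scientific, 1991, 429.

[11] P. A. Kalugin, *The square-triangle random-tiling model in the thermodynamic limit*, J. Phys. A 27 (1994), 3599.

[12] A. Knutson, T. Tao, C. Woodward, *The honeycomb model of $GL_n(\mathbb C)$ tensor products II*, J. Amer. Math. Soc. 17 (2004), 19.

[13] M. Oxborrow, C. L. Henley, *Random square-triangle tilings: a model for twelvefold-symmetric quasicrystals*, Phys. Rev. B 48 (1993), 6966.

[14] G. Pólya, G. Szegő, *Isoperimetric Inequalities in Mathematical Physics*, Princeton University Press, 1951.

[15] K. Purbhoo, *Puzzles, tableaux, and mosaics*, J. Algebraic Combin. 28 (2008), 461.

[16] C. Richard, M. Höffe, J. Hermisson, M. Baake, *Random tilings: concepts and examples*, J. Phys. A 31 (1998), 6385.

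[17] A. Ulugöl, G. Del Monte, E. K. Kempkes, F. Smallenburg, L. Filion, *Vacancy defects in square-triangle tilings and their implications for quasicrystals formed by square-shoulder particles*, arXiv:2602.03813.

[18] M. Widom, *Bethe ansatz solution of the square-triangle random tiling model*, Phys. Rev. Lett. 70 (1993), 2094.

[19] P. Zinn-Justin, *Littlewood–Richardson coefficients and integrable tilings*, arXiv:0809.2392.
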